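\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\Tr{\mathrm{Tr}}
\def\Spec{\mathrm{Spec}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Two points on a rationally connected variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two open problems on rationally connected varieties in
characteristic zero are equivalent: whether a rational point forces
unirationality, and whether it forces a second rational point. To this end we
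attach to a pointed $n$-fold $Y$ a birational form of $Y\times\P^n$ over a
rational function field that has exactly one rational point unless $Y$ is
unirational. In particular, density of rational points over the fields
$\C(t_1,\ldots,t_m)$ would imply that all complex rationally connected varieties
are unirational.
\end{abstract}

\maketitle

\tableofcontents

Unless stated otherwise, fields have characteristic zero and varieties are
geometrically integral. Unirationality always refers to the ground field.

\section{Introduction}
\label{section:intro}

Every unirational variety is rationally connected. Whether the converse holds is
one of the basic open problems of birational geometry (see \cite{Ko01},
\cite[Problem~5.7]{Ar05}). Over an arbitrary field it reads as follows.

\begin{question}
\label{question:unirational}
Let $Y$ be a smooth projective rationally connected variety over a field $k$
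such that $Y(k)\ne\varnothing$. Is $Y$ unirational?
\end{question}

The answer is generally expected to be negative already for $k=\C$. The usual
candidates are conic bundles over $\P^2$ with a discriminant of large degree (see
\cite{DJR26} for a recent partial result), and Fano hypersurfaces whose degree is
large and close to their dimension. However, no counterexample is known over any
field of characteristic zero.\footnote{The preprint \cite{Ma26} claims a positive
answer. We could not verify its argument, and we do not use it.}

Rational points of a unirational variety are Zariski dense. This leads to two
arithmetic versions of Question~\ref{question:unirational}, which are open as well
(cf.\ \cite{Wi10}, \cite{CT11}).

\begin{question}
\label{question:dense}
Under the same assumptions, is $Y(k)$ Zariski dense in $Y$?
\end{question}

\begin{question}
\label{question:two}
Under the same assumptions, if $\dim(Y)\ge 1$, does $Y(k)$ contain at least two
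points?
\end{question}

All three questions have a positive answer for cubic hypersurfaces of dimension
at least two \cite{Ko02}. For progress on surfaces, see \cite{KM17} and
\cite{CLOP26}. Over a given field, Questions~\ref{question:dense}
and~\ref{question:two} can be much easier than
Question~\ref{question:unirational}. Over $\C$ and over local fields they are
answered by the implicit function theorem. Over the function field of a complex
curve, rational points are dense by \cite{KMM92} and \cite{GHS03}. On the other
hand, function fields in several variables exhibit a different behavior in
positive characteristic.

\begin{example}[{\cite{Ko02}}]
\label{example:Kollar}
The cubic hypersurface $y^3-yz^2=t_1x_1^3+\ldots+t_mx_m^3$ over the field
$\mathbb{F}_3(t_1,\ldots,t_m)$ has only three rational points. It is regular, but
not smooth.
\end{example}

One could hope that nothing of this kind happens for smooth varieties in
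characteristic zero, so that Question~\ref{question:dense} has a positive answer
even though Question~\ref{question:unirational} does not. In this paper we rule
out this possibility by proving

\begin{theorem}
\label{theorem:equivalence}
Let $\mathcal{C}$ be one of the following classes of smooth projective varieties
of positive dimension: rationally connected, geometrically unirational, or
geometrically rational. Then the following three statements are equivalent.
\begin{itemize}
\item[(a)] For every $m\ge 0$, every variety in $\mathcal{C}$ over
$\Q(t_1,\ldots,t_m)$ that has a rational point has a second one.
\item[(b)] Over every field, every variety in $\mathcal{C}$ that has a rational
point has a Zariski dense set of rational points.
\item[(c)] Over every field, every variety in $\mathcal{C}$ that has a rational
point is unirational.
\end{itemize}
\end{theorem}

We stress that we do not decide whether these statements are true. Thus, the
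negative answers to Questions~\ref{question:dense} and~\ref{question:two} given
below are conditional on the existence of a non-unirational example.
Theorem~\ref{theorem:equivalence} is deduced from the following unconditional
result, in which $Y$ need not be rationally connected.

\begin{theorem}
\label{theorem:main}
Let $Y$ be a smooth projective variety of dimension $n\ge 1$ over a field $k$ such
that $Y(k)\ne\varnothing$. Put $K=k(t_0,t_1,\ldots,t_{2n})$. Then there is a smooth
projective variety $X$ over $K$ that becomes birational to $Y\times\P^n$ over
$\bar{K}$ and satisfies the following alternative:
\begin{itemize}
\item either $X(K)$ consists of exactly one point,
\item or $X$ is unirational over $K$, and $Y$ is unirational over $k$.
\end{itemize}
If $k$ is Hilbertian, then the variable $t_0$ can be omitted.
\end{theorem}

\begin{corollary}
\label{corollary:complex}
If some complex rationally connected $n$-fold is not unirational, then there is a
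smooth projective rationally connected $2n$-fold over $\C(t_0,\ldots,t_{2n})$ with
exactly one rational point.
\end{corollary}

\begin{corollary}
\label{corollary:conic}
If some smooth complex projective threefold with a conic bundle structure over
$\P^2$ is not unirational, then there is a smooth projective geometrically rational
fourfold over $\C(t_0,\ldots,t_4)$ with exactly one rational point.
\end{corollary}

If $Y$ is a Fano variety, then a variant of the construction keeps the
anticanonical divisor positive.

\begin{theorem}
\label{theorem:Fano}
Let $Y$ be a smooth Fano variety of positive dimension over a field $k$ such that
$Y(k)\ne\varnothing$. Then there are a finitely generated purely transcendental
extension $K/k$ and a smooth projective variety $X$ of positive dimension over $K$
such that $-K_X$ is nef and big, and the alternative of Theorem~\ref{theorem:main}
holds. If $-K_Y$ is linearly equivalent to a sum of two ample divisors, then $X$
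can be chosen to be a Fano variety.
\end{theorem}

\begin{corollary}
\label{corollary:Fano}
Suppose that no smooth Fano variety of positive dimension over a field
$\C(t_1,\ldots,t_m)$ has exactly one rational point. Then all smooth complex Fano
varieties of index at least $2$ are unirational. In particular, so are all smooth
hypersurfaces of degree at most $n$ in $\P^{n+1}$.
\end{corollary}

The mechanism behind these results is already visible in a simple special case.

\begin{theorem}
\label{theorem:baby}
Let $Y$ be a smooth $n$-dimensional variety over $k$, and let $f_1,\ldots,f_n$ be
regular functions on $Y$ that generate the maximal ideal of the local ring of a
point $o\in Y(k)$. Put $K=k(s_1,\ldots,s_n,t_1,\ldots,t_n)$, and let
$X^\circ\subset Y_K\times\A^{2n}$ be given by
$$
s_iu_i^2+t_iv_i^2=f_i,\qquad i=1,\ldots,n.
$$
Then $(o,0)$ is a smooth $K$-point of $X^\circ$. If $X^\circ$ has a $K$-point at
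which all $u_i$ and $v_i$ are non-zero, then $Y$ is unirational.
\end{theorem}

\begin{proof}
The first assertion holds because the differentials of $f_1,\ldots,f_n$ at $o$ are
independent. Let $(y,u,v)$ be a $K$-point at which all $u_i$ and $v_i$ are non-zero.
By Lemma~\ref{lemma:independent} below, the $2n$ elements $s_iu_i^2$ and $t_iv_i^2$ of
$K$ are algebraically independent over $k$. Hence so are $f_1(y),\ldots,f_n(y)$.
This means that the rational map $\A^{2n}\dashrightarrow Y$ defined by $y\in Y(K)$ is
dominant.
\end{proof}

\begin{remark}
\label{remark:credit}
The scheme $X^\circ$ is the twist of the scheme $u_i^2+v_i^2=f_i$ by the generic
torsor under the group $(\Z/2\Z)^{2n}$ of sign changes.
Lemma~\ref{lemma:independent} is a form of the theorem of Buhler and Reichstein
\cite{BR97} that this group has essential dimension $2n$. The correspondence between
rational points on twists and equivariant rational maps is developed in \cite{DR15}.
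Twists are known to produce varieties with few points, such as the generic quadratic
twist of an elliptic curve (see \cite[Section~2]{KT26}). What we add is that
\emph{every} variety with a smooth rational point is dominated, with geometrically
rational general fiber, by a variety that carries a group action with a smooth fixed
point and has the least dimension allowed by the essential dimension of the group.

Two earlier results are close in spirit. Colliot-Th\'el\`ene observed that
triviality of $R$-equivalence over function fields of complex curves would imply
unirationality of conic bundles over $\P^2$ (see \cite{CT11}). Poonen \cite{Po09} used
auxiliary fibrations to eliminate unwanted rational points over number fields.
\end{remark}

Here is how Theorem~\ref{theorem:baby} is upgraded to Theorem~\ref{theorem:main}. We
have to control the points where only some of the coordinates vanish, the points at
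infinity, and the common zeros of $f_1,\ldots,f_n$ other than $o$. We combine all
the coordinates into a single element $x$ of a field extension of degree $2n$, so that
the vanishing of one of them forces the vanishing of all. The same independence
argument then excludes points at infinity. The extra zeros of the $f_i$ are made
irrational by Hilbert's irreducibility theorem. Finally, if a second point exists,
then a substitution of the form $t\mapsto tw^2$ spreads it over the whole of $X$.

Section~\ref{section:preliminaries} contains the two standard tools that we need. In
Section~\ref{section:diagonal} we introduce bundles of twisted diagonal complete
intersections and describe their rational points. In Section~\ref{section:conics} we
take the fibers to be products of conics, and obtain Theorems~\ref{theorem:main}
and~\ref{theorem:equivalence} together with their corollaries.
Section~\ref{section:Fano} is devoted to Theorem~\ref{theorem:Fano}.

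\section{Preliminaries}
\label{section:preliminaries}

A variety $Y$ over $k$ is \emph{unirational} if there is a dominant rational map
$\A^m\dashrightarrow Y$ defined over $k$ for some $m$. Equivalently, some point in
$Y(k(t_1,\ldots,t_m))$ maps to the generic point of $Y$.

\begin{remark}
\label{remark:transcendental}
If $Y$ becomes unirational over $k(t_0)$, then $k(Y)$ embeds over $k$ into a field
$k(t_0,t_1,\ldots,t_m)$. Hence $Y$ is unirational over $k$.
\end{remark}

\begin{lemma}[{cf.\ \cite{BR97}}]
\label{lemma:independent}
Let $\tau_1,\ldots,\tau_N$ be independent variables over a field $k$, let
$x_1,\ldots,x_N$ be non-zero elements of $k(\tau_1,\ldots,\tau_N)$, and let $d\ge 2$.
Then $\tau_1x_1^d,\ldots,\tau_Nx_N^d$ are algebraically independent over $k$.
\end{lemma}

\begin{proof}
Let $\nu\colon k(\tau_1,\ldots,\tau_N)^*\to\Z^N$ be the valuation that assigns to a
polynomial its lexicographically smallest exponent. The matrix with rows
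$\nu(\tau_jx_j^d)$ is congruent to the identity matrix modulo $d$, so its determinant is
not zero. Hence distinct monomials in the elements $\tau_jx_j^d$ have distinct
valuations, and no non-trivial $k$-linear combination of them vanishes.
\end{proof}

We use Hilbertian fields only through the following properties.

\begin{theorem}[{\cite[Chapter~3]{Se08}, \cite[Chapters~12 and~13]{FJ08}}]
\label{theorem:Hilbert}
The field of rational functions in one variable over any field is Hilbertian. If $k$
is Hilbertian, then
\begin{itemize}
\item for every $N\ge 1$ there is $a\in k$ such that $T^N-a$ is irreducible in $k[T]$;
\item for every variety $I$ over $k$ and every dominant generically finite morphism
$I\to\A^m$ of degree at least $2$, the $k$-points of $\A^m$ outside the image of $I(k)$
are Zariski dense.
\end{itemize}
\end{theorem}

Suppose that $k$ is Hilbertian. Let $Y$ be a smooth projective variety of dimension
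$n\ge 1$ over $k$, let $o\in Y(k)$, and let $M$ be a very ample divisor with $M^n\ge 3$.
Denote by $V\subset H^0(Y,\O_Y(M))$ the space of sections that vanish at $o$. Given
$f=(f_1,\ldots,f_n)\in V^n$ and $c=(c_1,\ldots,c_n)$, we write $f_c=\sum c_if_i$. For a
linear subspace $C\subset\bar{k}^n$, let $Y_C\subset Y_{\bar{k}}$ be the subscheme given
by the equations $f_c=0$ for all $c\in C$.

\begin{lemma}
\label{lemma:sections}
Let $\Sigma$ be a finite set of non-zero linear subspaces of $\bar{k}^n$. Then there is
$f\in V^n$ such that
\begin{itemize}
\item[(i)] the subscheme $f_1=\ldots=f_n=0$ is finite and reduced, and $o$ is its only
$k$-point;
\item[(ii)] for every $C\in\Sigma$, the subscheme $Y_C$ is smooth of codimension
$\dim(C)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\bar{k}^n\in\Sigma$. Since $M$ is very ample, the only base point of
$V$ is $o$, and the differentials of the elements of $V$ span the cotangent space at
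$o$. So for $r\le n$, any $r$ general elements of $V\otimes\bar{k}$ cut out a smooth
subscheme of codimension $r$. Indeed, this is clear at $o$, and follows from Bertini's
theorem elsewhere. If $c^1,\ldots,c^r$ is a basis of $C$, then the linear map
$f\mapsto(f_{c^1},\ldots,f_{c^r})$ is surjective over $\bar{k}$. Hence (ii) holds on a
dense open subset $\Omega$ of the affine space $V^n$. Intersecting $\Omega$ with its
Galois conjugates, we may assume that it is defined over $k$. For $f\in\Omega$, the
subscheme $f_1=\ldots=f_n=0$ consists of $M^n$ reduced geometric points.

Put
$$
I=\Big\{(y,f)\in\big(Y\setminus\{o\}\big)\times V^n\ \Big|\ f_1(y)=\ldots=f_n(y)=0\Big\}.
$$
This is the total space of a vector bundle over $Y\setminus\{o\}$, so it is a variety.
The projection $I\to V^n$ is dominant and generically finite of degree $M^n-1\ge 2$. By
Theorem~\ref{theorem:Hilbert}, some $f\in\Omega(k)$ lies outside the image of $I(k)$.
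It satisfies both (i) and (ii).
\end{proof}

\section{Diagonal complete intersections}
\label{section:diagonal}

Let $k$ be a Hilbertian field, let $Y$ be a smooth projective variety of dimension
$n\ge 1$ over $k$, and let $o\in Y(k)$. In this section we fix
\begin{itemize}
\item an integer $d\ge 2$ and a divisor $H$ on $Y$ such that $dH$ is very ample and
$(dH)^n\ge 3$,
\item sections $f_1,\ldots,f_n\in H^0(Y,\O_Y(dH))$ that satisfy
Lemma~\ref{lemma:sections}(i),
\item a field extension $E/k$ of degree $N>n$ with a basis $e_1,\ldots,e_N$,
\item linearly independent $k$-linear maps $\lambda_1,\ldots,\lambda_n\colon E\to k$.
\end{itemize}

Put $K=k(t_1,\ldots,t_N)$. Then $E\otimes_kK=E(t_1,\ldots,t_N)$ is a field. It contains
the element
$$
t=t_1e_1+\ldots+t_Ne_N.
$$
For a $k$-algebra $R$, we extend the maps $\lambda_i$ linearly to $E\otimes_kR$. By the
\emph{coordinates} of an element of $E\otimes_kR$ we mean its coefficients in the basis
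$e_1,\ldots,e_N$.

Let $\sigma_1,\ldots,\sigma_N$ be the $k$-embeddings of $E$ into $\bar{k}$. We extend
them $K$-linearly to embeddings of $E\otimes_kK$ into $\bar{k}(t_1,\ldots,t_N)$. The matrix
$(\sigma_j(e_i))$ is invertible. Therefore, the elements $\tau_j=\sigma_j(t)$ are
independent variables that generate $\bar{k}(t_1,\ldots,t_N)$ over $\bar{k}$.

\begin{lemma}
\label{lemma:generic}
For every non-zero $x\in E\otimes_kK$, the $N$ coordinates of $tx^d$ are algebraically
independent over $k$. In particular, so are $\lambda_1(tx^d),\ldots,\lambda_n(tx^d)$.
\end{lemma}

\begin{proof}
Since $E\otimes_kK$ is a field, we have $\sigma_j(x)\ne 0$ for every $j$. By
Lemma~\ref{lemma:independent}, the elements $\sigma_j(tx^d)=\tau_j\sigma_j(x)^d$ are
algebraically independent over $\bar{k}$. They differ from the coordinates of $tx^d$ by
an invertible linear substitution with coefficients in $\bar{k}$. The last assertion
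holds because the $\lambda_i$ are linearly independent.
\end{proof}

Let $\pi\colon P\to Y_K$ be the bundle of lines in the vector bundle
$$
\big(E\otimes_k\O_{Y_K}(H)\big)\oplus\O_{Y_K}.
$$
Let $U\subset Y$ be an open subset with a trivialization of $\O_Y(H)$, both defined over
$k$. Then the $f_i$ become regular functions on $U$, and $\pi^{-1}(U_K)=U_K\times\P^N$. We
write its points over a field $R\supset K$ as $(y,[x:z])$, where $y\in U(R)$,
$x\in E\otimes_kR$ and $z\in R$. Let $Z\subset P$ be the subscheme given by
\begin{equation}
\label{equation:Z}
\lambda_i\big(tx^d\big)=f_i(y)z^d,\qquad i=1,\ldots,n.
\end{equation}
A change of trivialization multiplies $x$ by a unit and $f_i$ by the $d$-th power of
this unit, so $Z$ is well defined. It contains the $K$-point $O=(o,[0:1])$.

\begin{lemma}
\label{lemma:smooth-at-O}
The scheme $Z$ is smooth of dimension $N$ at the point $O$.
\end{lemma}

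\begin{proof}
We work in the chart $z=1$. Since $d\ge 2$, the left-hand sides of \eqref{equation:Z} have
zero differentials at $O$. The differentials of $f_1,\ldots,f_n$ at $o$ are independent by
Lemma~\ref{lemma:sections}(i), and $\dim(P)=N+n$.
\end{proof}

Suppose that $Z$ has a $K$-point $Q\ne O$. Let $y\in Y(K)$ be its projection. Choose $U$ as
above that contains the image of $y\colon\Spec(K)\to Y$, and write $Q=(y,[x:z])$.

\begin{lemma}
\label{lemma:nonzero}
One has $x\ne 0$ and $z\ne 0$.
\end{lemma}

\begin{proof}
If $x=0$, then $z\ne 0$, so that $y$ is a $K$-point of the finite $k$-scheme
$f_1=\ldots=f_n=0$. Since $k$ is algebraically closed in $K$, this point comes from a
$k$-point. Hence $y=o$ by Lemma~\ref{lemma:sections}(i), which contradicts $Q\ne O$.
Thus $x\ne 0$. Now $\lambda_1(tx^d)\ne 0$ by Lemma~\ref{lemma:generic}, and
\eqref{equation:Z} gives $z\ne 0$.
\end{proof}

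From now on we normalize the coordinates of $Q$ so that $z=1$.

\begin{lemma}
\label{lemma:Y-unirational}
The variety $Y$ is unirational over $k$.
\end{lemma}

\begin{proof}
By \eqref{equation:Z} and Lemma~\ref{lemma:generic}, the elements $f_1(y),\ldots,f_n(y)$
of $K$ are algebraically independent over $k$. The functions $f_i$ on $U$ are defined over
$k$, so these elements lie in the residue field of the image of $y\colon\Spec(K)\to Y$.
Since $\dim(Y)=n$, this image is the generic point of $Y$.
\end{proof}

\begin{lemma}
\label{lemma:Z-unirational}
If $Z$ is a variety, then it is unirational over $K$.
\end{lemma}

\begin{proof}
Take new variables $w_1,\ldots,w_N$, and put $K'=K(w_1,\ldots,w_N)$ and $w=\sum w_je_j$.
Extend the maps $\sigma_j$ linearly over $K'$. The elements
$\sigma_j(tw^d)=\tau_j\sigma_j(w)^d$ are algebraically independent over
$\bar{k}(t_1,\ldots,t_N)$, because the elements $\sigma_j(w)$ are. Hence the coordinates
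$t_1',\ldots,t_N'$ of $tw^d$ are algebraically independent over $K$.

Let $\iota\colon K\to K'$ be the $k$-embedding with $\iota(t_j)=t_j'$. By the above, the
subfields $K$ and $\iota(K)$ of $K'$ are linearly disjoint over $k$. We also write $\iota$
for the induced maps $E\otimes_kK\to E\otimes_kK'$ and $U(K)\to U(K')$, so that
$\iota(t)=tw^d$. The maps $\lambda_i$ and the functions $f_i$ are defined over $k$. Thus,
applying $\iota$ to the equalities $\lambda_i(tx^d)=f_i(y)$, we get
$$
\lambda_i\Big(t\big(w\,\iota(x)\big)^d\Big)=f_i\big(\iota(y)\big),\qquad i=1,\ldots,n.
$$
Therefore $Q'=(\iota(y),[w\,\iota(x):1])$ is a point of $Z(K')$, where $K'$ is regarded as
an extension of $K$ by the usual inclusion.

The residue field of the image of $Q'\colon\Spec(K')\to Z$ contains $K$ and the
coordinates of $w\,\iota(x)$. So it contains the $N$ coordinates of
$$
t\big(w\,\iota(x)\big)^d=\iota\big(tx^d\big).
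$$
They lie in $\iota(K)$, and they are algebraically independent over $k$ by
Lemma~\ref{lemma:generic}. Hence they are algebraically independent over $K$. Since
$\dim(Z)=N$ by Lemma~\ref{lemma:smooth-at-O}, the image of $Q'$ is the generic point of
$Z$.
\end{proof}

We now drop the assumption that the point $Q$ exists. If $Z$ is a variety, then by
\cite{Hi64} there is a birational morphism $X\to Z$ from a smooth projective variety
over $K$ that is an isomorphism over the smooth locus of $Z$.

\begin{corollary}
\label{corollary:alternative}
Suppose that $Z$ is a variety. Then either $X(K)$ consists of exactly one point, or $X$ is
unirational over $K$ and $Y$ is unirational over $k$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemma:smooth-at-O}, the fiber of $X\to Z$ over $O$ is a single $K$-point. Any
other $K$-point of $X$ maps to a point of $Z(K)$ different from $O$, and then
Lemmas~\ref{lemma:Y-unirational} and~\ref{lemma:Z-unirational} apply.
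\end{proof}

\section{Products of conics}
\label{section:conics}

Let $k$, $Y$ and $o$ be as in Section~\ref{section:diagonal}. Put $d=2$ and $N=2n$. Choose
a very ample divisor $H$ with $(2H)^n\ge 3$, and choose $f_1,\ldots,f_n$ by
Lemma~\ref{lemma:sections} with $M=2H$.

By Theorem~\ref{theorem:Hilbert}, there is an extension $E=k(\theta)$ of degree $2n$ with
$\theta^{2n}\in k$. Put $F=k(\theta^2)$. Then $[F:k]\le n$ and $[E:F]\le 2$, so both
inequalities are equalities. Fix a basis $b_1,\ldots,b_n$ of $F$ over $k$, and define
$\lambda_1,\ldots,\lambda_n$ by
$$
\Tr_{E/F}(e)=\lambda_1(e)b_1+\ldots+\lambda_n(e)b_n.
$$
These maps are linearly independent, because the trace is surjective. Let $Z$ be the
scheme \eqref{equation:Z} for these data.

\begin{lemma}
\label{lemma:split}
Over $\bar{K}$, there are linear coordinates $u_1,v_1,\ldots,u_n,v_n$ on
$E\otimes_k\bar{K}$ in which $Z$ is given by
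$$
u_iv_i=g_i(y)z^2,\qquad i=1,\ldots,n,
$$
where $g_1,\ldots,g_n$ are non-zero sections of $\O_{Y_{\bar{k}}}(2H)$.
\end{lemma}

\begin{proof}
Let $\rho_1,\ldots,\rho_n$ be the $k$-embeddings of $F$ into $\bar{k}$. Number the
embeddings of $E$ so that $\sigma_i$ and $\sigma_{n+i}$ extend $\rho_i$. The functions
$x_j=\sigma_j(x)$ are linear coordinates on $E\otimes_k\bar{K}$. Multiplying the system
\eqref{equation:Z} by the invertible matrix $(\rho_i(b_j))$, we turn it into
$$
\tau_ix_i^2+\tau_{n+i}x_{n+i}^2=g_i(y)z^2,\qquad g_i=\sum_{j=1}^n\rho_i(b_j)f_j.
$$
The sections $f_j$ are linearly independent by Lemma~\ref{lemma:sections}(i), so
$g_i\ne 0$. It remains to factor each left-hand side into two independent linear forms.
\end{proof}

\begin{lemma}
\label{lemma:birational}
The scheme $Z$ is a variety, and $Z_{\bar{K}}$ is birational to $Y_{\bar{K}}\times\P^n$.
\end{lemma}

\begin{proof}
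We work over $\bar{K}$. By Lemma~\ref{lemma:split}, the hyperplane $z=0$ meets every fiber
of $Z\to Y$ in a union of linear spaces of dimension $n-1$. So every fiber has dimension
at most $n$, and $Z\cap\{z=0\}$ has dimension $2n-1$. On the other hand, the scheme $Z$ is
cut out by $n$ equations in the smooth variety $P$ of dimension $3n$. Hence every
irreducible component of $Z$ has dimension $2n$, dominates $Y$, and is not contained in
$\{z=0\}$.

Let $U\subset Y$ be a dense open subset on which $\O_Y(H)$ is trivial and no $g_i$
vanishes. By the above, the open subscheme of $Z$ where $y\in U$ and $z\ne 0$ is dense. By
Lemma~\ref{lemma:split}, it is isomorphic to $U\times\mathbb{G}_m^n$. Thus $Z$ is
irreducible and generically reduced. Being a local complete intersection, it is
Cohen--Macaulay, and hence reduced.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
If $k$ is Hilbertian, then the assertion without the variable $t_0$ follows from
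Lemma~\ref{lemma:birational} and Corollary~\ref{corollary:alternative}. In general, we
apply this case to $Y$ over the Hilbertian field $k(t_0)$ and use
Remark~\ref{remark:transcendental}.
\end{proof}

Corollary~\ref{corollary:complex} is the case $k=\C$ of Theorem~\ref{theorem:main}, applied
to a smooth projective model.

\begin{proof}[Proof of Corollary~\textup{\ref{corollary:conic}}]
Let $W\to\P^2$ be the given conic bundle, and let $b\in\P^2$ be a point over which it is
smooth. Let $k=\C(t_0)$ be the function field of the pencil of lines through $b$, and let
$Y\subset W_k$ be the preimage of the generic line of this pencil. The surface $Y$ is
smooth along the fiber over $b$ by the choice of $b$, and elsewhere by Bertini's theorem.
It is a conic bundle over $\P^1_k$, so it is geometrically rational by Tsen's theorem. The
fiber over $b$ contains $k$-points. Since $k(Y)=\C(W)$, the surface $Y$ is not unirational
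over $k$. Now we apply Theorem~\ref{theorem:main} over the Hilbertian field $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:equivalence}}]
Our fields are infinite, so (c) implies (b). Clearly (b) implies (a).

Suppose that (a) holds. Note that membership in $\mathcal{C}$ is not affected by extending
the ground field, and depends only on the geometric birational type of a smooth projective
variety. Moreover, the class $\mathcal{C}$ contains projective spaces and is closed under
products.

Let $Y$ be a variety in $\mathcal{C}$ over a field $k$ such that $Y(k)\ne\varnothing$. The
variety $Y$ and its point descend to a finitely generated subfield, and it suffices to prove
unirationality there. So we may assume that $k$ is a finite extension of a field
$k_0=\Q(s_1,\ldots,s_r)$. Let $Y_0$ be the Weil restriction of $Y$ from $k$ to $k_0$. It is a
smooth projective variety with $Y_0(k_0)=Y(k)\ne\varnothing$. Over the algebraic closure it
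is the product of the conjugates of $Y$, so it belongs to $\mathcal{C}$.

Let $X$ be the variety attached to $Y_0$ by Theorem~\ref{theorem:main}. It belongs to
$\mathcal{C}$, it is defined over a finitely generated purely transcendental extension of
$\Q$, and it has a rational point. By (a), it has a second one. Hence $Y_0$ is unirational
over $k_0$. The canonical morphism $(Y_0)_k\to Y$ is geometrically the projection to one of
the factors, so it is surjective. Therefore $Y$ is unirational over $k$.
\end{proof}

\section{Fano varieties}
\label{section:Fano}

In this section we prove Theorem~\ref{theorem:Fano}. Let $Y$ be a smooth Fano variety of
dimension $n\ge 1$ over $k$, and let $o\in Y(k)$. By Theorem~\ref{theorem:Hilbert} and
Remark~\ref{remark:transcendental}, we may assume that $k$ is Hilbertian. Write
$$
-K_Y\sim H+B,
$$
where $H$ is ample, and $B$ is ample if such a decomposition exists. Otherwise we take
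$H=-K_Y$ and $B=0$.

Choose $d\ge 2$ such that $dH$ is very ample and $(dH)^n\ge 3$, and put $N=dn$. Let
$E=k(\theta)$ be an extension of degree $N$, and put
$$
\lambda_i(e)=\Tr_{E/k}\big(\theta^{i-1}e\big),\qquad i=1,\ldots,n.
$$
These maps are linearly independent, since the trace form is non-degenerate. The numbers
$\theta_j=\sigma_j(\theta)$ are pairwise distinct.

We identify a vector $c=(c_1,\ldots,c_n)$ with the polynomial $c(T)=\sum c_iT^{i-1}$. For a
subset $J\subset\{1,\ldots,N\}$ with $|J|\le n-1$, put
$$
C_J=\Big\{c\in\bar{k}^n\ \Big|\ c(\theta_j)=0\ \text{for all}\ j\in J\Big\}.
$$
Choose $f_1,\ldots,f_n$ by Lemma~\ref{lemma:sections}, with $M=dH$ and with $\Sigma$ the set
of all subspaces $C_J$. Let $Z$ be the scheme \eqref{equation:Z} for these data. Over
$\bar{K}$, in the coordinates $u_j=\tau_j^{1/d}\sigma_j(x)$, it is given by
\begin{equation}
\label{equation:Vandermonde}
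\sum_{j=1}^N\theta_j^{i-1}u_j^d=f_i(y)z^d,\qquad i=1,\ldots,n.
\end{equation}

\begin{lemma}
\label{lemma:Fano-smooth}
The scheme $Z$ is a smooth variety of dimension $N$.
\end{lemma}

\begin{proof}
We work over $\bar{K}$. Suppose that the differentials of the equations
\eqref{equation:Vandermonde} are dependent at a point $(y,[u:z])\in Z$. Then for some
non-zero $c\in\bar{K}^n$, all first derivatives of
$$
\sum_{j=1}^Nc(\theta_j)u_j^d-f_c(y)z^d
$$
vanish at this point. Put $J=\{j\mid u_j\ne 0\}$. Differentiating with respect to $u_j$, we
see that $c(\theta_j)=0$ for all $j\in J$. Hence $|J|\le n-1$ and $c\in C_J\otimes\bar{K}$.

If $z=0$, then \eqref{equation:Vandermonde} is a linear relation among at most $n-1$ columns
of a Vandermonde matrix with $n$ rows. This forces $u=0$, which is impossible. Thus $z\ne 0$.
Now \eqref{equation:Vandermonde} gives $f_{c'}(y)=0$ for all $c'\in C_J$, so that $y$ is a
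point of $Y_{C_J}$. Differentiating along $Y$, we see that the differential of $f_c$ vanishes
at $y$. This contradicts Lemma~\ref{lemma:sections}(ii).

Therefore $Z$ is smooth of dimension $N$. Every fiber of $Z\to Y$ is cut out in $\P^N$ by
$n<N$ equations, so it is non-empty and connected. Hence $Z$ is connected.
\end{proof}

Let $L$ be the divisor $z=0$ on $P$, so that $\O_P(L)\cong\O_P(1)$. Put $A=L+\pi^*(H)$.

\begin{lemma}
\label{lemma:canonical}
One has $-K_Z\sim\big(A+\pi^*(B)\big)\vert_Z$.
\end{lemma}

\begin{proof}
The relative Euler sequence gives
$$
-K_P\sim(N+1)L+\pi^*\big(NH-K_Y\big)\sim(N+1)A+\pi^*(B).
$$
The variety $Z$ is a complete intersection of $n$ divisors in $|dA|$, and $N=dn$. It remains
to apply the adjunction formula.
\end{proof}

\begin{lemma}
\label{lemma:positive}
The divisor $-K_Z$ is nef and big. If $B$ is ample, then $-K_Z$ is ample.
\end{lemma}

\begin{proof}
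The sections $u_1^d,\ldots,u_N^d$ and $gz^d$, where $g$ runs over $H^0(Y,\O_Y(dH))$, have no
common zeros on $P$. Hence $|dA|$ is base point free, and $A$ is nef. So $-K_Z$ is nef by
Lemma~\ref{lemma:canonical}.

The divisors $L$ and $A$ are $\pi$-ample. Let $\varepsilon$ be a sufficiently small positive
rational number. Then
$$
A=(1-\varepsilon)L+\big(\varepsilon L+\pi^*(H)\big),
$$
where the second summand is ample. Since $O\notin L$, the divisor $L\vert_Z$ is effective. Thus
$A\vert_Z$ is big, and so is $-K_Z$. If $B$ is ample, then
$$
A+\pi^*(B)=(1-\varepsilon)A+\big(\varepsilon A+\pi^*(B)\big)
$$
is the sum of a nef divisor and an ample one, so it is ample.
\end{proof}

By Lemmas~\ref{lemma:Fano-smooth} and~\ref{lemma:positive} and
Corollary~\ref{corollary:alternative}, the variety $X=Z$ has all the properties listed in
Theorem~\ref{theorem:Fano}. Corollary~\ref{corollary:Fano} follows, because the anticanonical
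class of a Fano variety of index at least $2$ is a sum of two ample classes.

\end{document}
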